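\documentclass[runningheads,envcountsame,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\defemph}[1]{\textbf{\emph{#1}}}
\newcommand{\tuple}[1]{\langle#1\rangle}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Sorting Networks Need $1.38\,n\log n$ Comparators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that every sorting network on $n$ channels has at least $1.38\,n\log_2 n-O(n\log\log n)$ comparators. The best previous leading constant, $1.12$, dates from 1995. The bound also holds, up to lower-order terms, for networks that sort only almost all inputs. For networks whose comparators sort $k=n^{o(1)}$ values at a time we prove that $(2-o(1))\,n\log n/(k\log k)$ comparators are needed. For large $k$ this is twice the information-theoretic bound, and we show that $2$ is the exact constant for sorting almost all inputs. The proofs use entropy arguments and no computer search.
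\end{abstract}

\section{Introduction}

Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that $n$ numbers can be sorted by a network of $O(n\log n)$ comparators, and counting shows that $\log n!=n\log n-O(n)$ comparisons are necessary. (Logarithms are to base $2$.) For adaptive algorithms counting gives the right leading constant, as MergeSort shows. A network has to fix its comparisons in advance, and the basic question of the subject is how much this costs.

For few inputs the question has been answered by computer. Bundala and Z\'avodn\'y~\cite{BZ} determined the optimal depth for $n\le16$, and Ehlers and M\"uller~\cite{EM} added $n=17$. The optimal size is known for $n\le12$~\cite{Codish,Harder}. Much less is known for large $n$. In 1972 Van Voorhis~\cite{VV} improved the counting bound by a lower-order term. In 1995 Kahale, Leighton, Ma, Plaxton, Suel and Szemer\'edi~\cite{Kahale} proved that $(1.12-o(1))\,n\log n$ comparators are necessary. We know of no later improvement.

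We raise this constant to $1.38$, which more than triples the proven excess over the counting bound. We follow a random element through the network. Each comparator on its way gives at most one bit of information about its rank, less the uncertainty about which output it takes. We then show that merging elements of nearby rank onto common channels, which every sorting network has to do, forces much of this uncertainty.

We also study comparators that sort $k$ values at once, a model proposed in \cite[Ex.~5.3.4--54]{Knuth}. Here a second argument gives twice the counting bound when $k$ is large. A simple construction attains this on almost all inputs, so in that setting the cost of fixing the comparisons in advance is determined exactly.

\section{Sorting Networks}

A \defemph{comparator} $\tuple{u,v}$ places the smaller of the values on channels $u\ne v$ on $u$ and the larger on $v$. A \defemph{comparator network} $C$ is a sequence of comparators. Their number $s$ is the \defemph{size} of $C$, and $C_t$ is the prefix formed by the first $t$ of them. We call $C$ a \defemph{sorting network} if its output is always sorted, and write $S(n)$ for the least size of a sorting network on $n$ channels.

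More generally, a \defemph{sorter} is a tuple of $j\ge2$ distinct channels, and it places the $i$th smallest of their values on the $i$th channel of the tuple. A \defemph{$k$-network} is a sequence of sorters with at most $k$ channels each. Networks commute with non-decreasing maps applied to the values. On Boolean inputs, from $\bb^n=\{0,1\}^n$, they are monotone and preserve the number of ones.

We write $H$ for Shannon entropy. For $a,b\ge0$ let
\[
f(a,b)=a\log(1+b/a),\qquad \eta(a,b)=f(a,b)+f(b,a),
\]
with $f(0,b)=0$. Thus $\eta(a,b)$ is $a+b$ times the entropy of a coin with odds $a:b$. Both functions are non-decreasing in each argument, concave, and homogeneous of degree one. Concave homogeneous functions are superadditive, a fact we use repeatedly.

\subsection{Known Bounds on the Size}

Fig.~\ref{fig:bounds} compares our bounds with earlier ones. Its upper bounds for $k=2$ come from networks of depth $1830\log n$~\cite{Chvatal} and about $7.44\log n$~\cite{LP}. On depth, the lower bounds $(3.27-o(1))\log n$ for sorting networks~\cite{Kahale} and $2\log_k n-O(1)$ for sorting $k$-networks~\cite{DKP} are known. A depth bound does not imply a size bound, since layers may be nearly empty.

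\begin{figure}
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Previous lower bound & New lower bound & Upper bound\\
\hline
$k=2$, all inputs & $1.12$ \cite{Kahale} & $1.38$ & $915$ \cite{Chvatal}\\
$k=2$, almost all inputs & $1.12$ \cite{Kahale} & $1.38$ & $3.72$ \cite{LP}\\
large $k$, all inputs & $1$ & $2$ & $O(1)$ \cite{Chvatal}\\
large $k$, almost all inputs & $1$ & $2$ & $2$ (Lemma~\ref{lem:upper})\\
\hline
\end{tabular}
\caption{Leading constants of the size, in units of $n\log n$ for $k=2$ and of $n\log n/(k\log k)$ for large $k$. Large means $(\log n)^{\omega(1)}\le k\le n^{o(1)}$.}
\label{fig:bounds}
\end{figure}

\section{Labelling the Boolean Cube}

In this section we define two potentials that every sorting network must change by about $\log n$. The first follows the entropy argument of Miltersen, Paterson and Tarui for merging networks~\cite{MPT}. The second counts edges of the cube, in the manner of Khrapchenko~\cite{Khrapchenko} and Boppana~\cite{Boppana}. What is new is the inequality between them proved in Section~\ref{sec:bound}. Throughout, $C$ is a comparator network of size $s$ on $n\ge2$ channels.

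\subsection{Labels and Degrees}

An \defemph{edge} of \defemph{level} $r$ is a pair $(x,y)\in\bb^n\times\bb^n$ with $x\le y$, where $x$ has $r-1$ ones and $y$ has $r$. The vectors $C_t(x)$ and $C_t(y)$ differ on exactly one channel, which we call the \defemph{label} $\ell_t$ of the edge.

Choose an input permutation and a number $r\in\{1,\dots,n\}$ uniformly and independently. Let $x$ and $y$ mark the $r-1$ and the $r$ largest inputs. This gives a random edge, and each edge of level $r$ has probability
\[
\pi_r=\frac{(r-1)!\,(n-r)!}{n\cdot n!},\qquad\text{so that}\qquad \frac{\pi_r}{\pi_{r+1}}=\frac{n-r}{r}.
\]
The label $\ell_t$ is the channel holding the $r$th largest input after $t$ comparators. In particular $\ell_t$ is uniformly distributed. The \defemph{information} of $C$ is
\[
I(C)=\log n-H(\ell_s\mid r).
\]
A sorting network has $I(C)=\log n$. If $C$ sorts a fraction $\rho$ of all permutations, then $I(C)\ge\rho\log n-1$ by Fano's inequality.

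Let $A_t(x,u)$ be the number of edges $(x,\cdot)$ with $\ell_t=u$, and $B_t(y,u)$ the number of edges $(\cdot,y)$ with $\ell_t=u$. For an edge $(x,y)$ of level $r$ with $\ell_t=u$ put
\[
\alpha_t=\frac{A_t(x,u)}{n-r+1},\qquad \beta_t=\frac{B_t(y,u)}{r}.
\]
These are the conditional probabilities of the label $u$ given $x$ and given $y$.

\subsection{Two Potentials}

Let $K=\lceil\log n\rceil$, and let $\xi$ be uniform on $\{0,\dots,K-1\}$ and independent of everything else. The variable $Z=(\xi,\lfloor(r+\xi)/K\rfloor)$ is a blurred version of the level. Define
\[
\Phi_t=H(\ell_t\mid Z),\qquad
\Psi_t=\tfrac12\,\E\bigl[\log(\alpha_t+3\beta_t)+\log(\alpha_t+\beta_t/3)\bigr].
\]

\begin{lemma}\label{lem:ends}
We have $\Phi_0-\Phi_s\ge I(C)-\log K$ and $\Psi_s-\Psi_0\ge I(C)-6$.
\end{lemma}
\begin{proof}
The label $\ell_0$ is independent of $Z$, so $\Phi_0=\log n$. Also $\Phi_s\le H(\ell_s\mid r)+H(r\mid Z)\le H(\ell_s\mid r)+\log K$.

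Initially $\alpha_0=1/(n-r+1)$ and $\beta_0=1/r$, so $\alpha_0+3\beta_0\le 6n/(r(n-r+1))$. Hence
\[
\Psi_0\le\log(6n)-\tfrac2n\log n!\le\log6+2\log e-\log n\le 6-\log n.
\]
Finally $\Psi_s\ge\E\log\alpha_s=-H(\ell_s\mid x)\ge-H(\ell_s\mid r)$, because $x$ determines $r$.
\qed
\end{proof}

\subsection{Squares}

Changes of the input that end on different channels do not interfere with each other. The next lemma makes this precise. It is close to the access stability lemma of~\cite{DKP}.

\begin{lemma}\label{lem:square}
Fix $t$ and channels $u\ne v$. Let $y\ne y'$ have the same number of ones and differ in two positions, and let $x=y\wedge y'$ and $z=y\vee y'$. The edges $(x,y)$ and $(x,y')$ have labels $u$ and $v$, respectively, if and only if $(y',z)$ and $(y,z)$ have labels $u$ and $v$, respectively.
\end{lemma}
\begin{proof}
Suppose the first condition holds. By monotonicity, $C_t(z)$ has all ones of $C_t(x)$ together with ones on $u$ and $v$. It has exactly two more ones than $C_t(x)$, so it has no others. This gives the second condition. The converse follows by exchanging zeros and ones.
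\qed
\end{proof}

We call such a quadruple $(x,y,y',z)$ a \defemph{square} for $u$ and $v$. Every edge $(\cdot,z)$ with label $u$ forms a square with $(y,z)$, and so yields its own edge $(\cdot,y)$ with label $u$. Similarly, every edge $(x,\cdot)$ with label $u$ yields its own edge $(y',\cdot)$ with label $u$. Hence every square satisfies
\begin{equation}\label{eq:mono}
B_t(y,u)\ge B_t(z,u),\qquad A_t(y',u)\ge A_t(x,u),
\end{equation}
and the same holds with $(u,y)$ and $(v,y')$ exchanged.

\section{A Lower Bound on the Size}\label{sec:bound}

We now bound the effect of a single comparator on the two potentials. Let the $t$th comparator be $\tuple{u,v}$. Labels, degrees $A,B$ and squares refer to time $t-1$ unless we say otherwise.

An edge $(x,y)$ with label $u$ or $v$ is \defemph{low} if the other of the two channels carries $0$, and \defemph{high} if it carries $1$. The comparator gives all low edges the label $v$ and all high edges the label $u$. It affects no other labels. Consequently:
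\begin{itemize}
\item On a low edge $(x,y)$, the numerator of $\alpha$ becomes $A(x,u)+A(x,v)$. The value $\beta$ is unchanged, since only one of the two channels carries $1$ in $C_{t-1}(y)$.
\item On a high edge $(x,y)$, the numerator of $\beta$ becomes $B(y,u)+B(y,v)$, and $\alpha$ is unchanged.
\item On all other edges $\alpha$ and $\beta$ are unchanged.
\end{itemize}

The two lower edges of a square are low and the two upper edges are high. By Lemma~\ref{lem:square}, a low edge $(x,\cdot)$ with label $u$ lies in exactly $A(x,v)$ squares, and a high edge $(\cdot,z)$ with label $u$ lies in exactly $B(z,v)$ squares. The same holds with $u$ and $v$ exchanged. So only edges that lie in a square contribute to $\Psi_t-\Psi_{t-1}$.

Divide the probability of each such edge equally among its squares. Consider a square $Q=(x,y,y',z)$ whose lower edges have level $r$, and abbreviate $A_u=A(x,u)$ and $B_u=B(z,u)$, and likewise for $v$. From its edges $(x,y)$, $(x,y')$, $(y',z)$ and $(y,z)$ it receives, in this order,
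\[
p_v=\frac{\pi_r}{A_v},\qquad p_u=\frac{\pi_r}{A_u},\qquad
q_v=\frac{\pi_{r+1}}{B_v},\qquad q_u=\frac{\pi_{r+1}}{B_u}.
\]
Put $p_Q=p_u+p_v$ and $q_Q=q_u+q_v$.

\subsection{The Effect on $\Phi$}

Each square contains edges that leave the comparator by both outputs, at almost the same level. This limits what the comparator can reveal about the level.

\begin{lemma}\label{lem:phi}
$\Phi_{t-1}-\Phi_t\le\frac2n-\bigl(1-\frac1K\bigr)\sum_Q\eta(p_Q,q_Q)$.
\end{lemma}
\begin{proof}
Let $\ell^*$ be the label with $u$ and $v$ identified. It is the same before and after the comparator. Since $\Pr[\ell_{t-1}\in\{u,v\}]=2/n$, the chain rule gives
\begin{align*}
\Phi_{t-1}&\le H(\ell^*\mid Z)+2/n,\\
\Phi_t&=H(\ell^*\mid Z)+\textstyle\sum_\zeta\eta\bigl(\Pr[\text{low},Z=\zeta],\Pr[\text{high},Z=\zeta]\bigr).
\end{align*}
Take a square $Q$ with levels $r$ and $r+1$. For $K-1$ of the $K$ values of $\xi$, both levels give the same value $\zeta$ of $Z$. For each of these values, $Q$ contributes $p_Q/K$ and $q_Q/K$ to the two arguments of the corresponding term. As $\eta$ is monotone, superadditive and homogeneous, the sum over $\zeta$ is at least $(1-1/K)\sum_Q\eta(p_Q,q_Q)$.
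\qed
\end{proof}

\subsection{The Effect on $\Psi$}

The same squares account for all growth of $\Psi$. Define
\[
G(p,q)=\frac12\sum_{\kappa\in\{3,1/3\}}\left[p\log\Bigl(1+\frac{q}{q+\kappa p}\Bigr)+q\log\Bigl(1+\frac{p}{p+\kappa q}\Bigr)\right].
\]

\begin{lemma}\label{lem:psi}
$\Psi_t-\Psi_{t-1}\le\sum_Q G(p_Q,q_Q)$.
\end{lemma}
\begin{proof}
Fix a square $Q$ and $\kappa\in\{3,1/3\}$. The function $P_\kappa(p,q)=(1/p+\kappa/q)^{-1}$ is concave and homogeneous, hence superadditive. On the edge $(x,y)$, the quantity $\log(\alpha+\kappa\beta)$ grows by
\begin{align*}
\log\Bigl(1+\frac{A_v}{A_u+\kappa B(y,u)\frac{n-r+1}{r}}\Bigr)
&\le\log\Bigl(1+\frac{A_v}{A_u+\kappa B_u\,\pi_r/\pi_{r+1}}\Bigr)\\
&=\log\Bigl(1+\frac{P_\kappa(p_u,q_u)}{p_v}\Bigr),
\end{align*}
where we used~\eqref{eq:mono}. This edge has weight $p_v$ in $Q$. Adding the symmetric term for $(x,y')$, the two lower edges contribute at most
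\[
f\bigl(p_v,P_\kappa(p_u,q_u)\bigr)+f\bigl(p_u,P_\kappa(p_v,q_v)\bigr)
\le f\bigl(p_Q,P_\kappa(p_Q,q_Q)\bigr).
\]
The right side equals $p_Q\log(1+q_Q/(q_Q+\kappa p_Q))$.

On the edge $(y',z)$, which has level $r+1$, the growth is
\begin{align*}
\log\Bigl(1+\frac{B_v}{B_u+\kappa^{-1}A(y',u)\frac{r+1}{n-r}}\Bigr)
&\le\log\Bigl(1+\frac{B_v}{B_u+\kappa^{-1}A_u\,\pi_{r+1}/\pi_r}\Bigr)\\
&=\log\Bigl(1+\frac{P_{1/\kappa}(q_u,p_u)}{q_v}\Bigr).
\end{align*}
As before, the two upper edges contribute at most $q_Q\log(1+p_Q/(p_Q+\kappa^{-1}q_Q))$. Now average over $\kappa$ and sum over $Q$.
\qed
\end{proof}

\subsection{Comparing the Two Effects}

\begin{lemma}\label{lem:ineq}
For all $p,q>0$ we have $\eta(p,q)\ge1.76\,G(p,q)$.
\end{lemma}
\begin{proof}
By homogeneity we may take $p=(1+\tau)/2$ and $q=(1-\tau)/2$ with $|\tau|<1$. We use natural logarithms on both sides. Then
\[
\eta=\ln2-\sum_{j\ge1}\frac{\tau^{2j}}{2j(2j-1)},\qquad
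G=\frac{(1+\tau)\ln R(\tau)+(1-\tau)\ln R(-\tau)}{4},
\]
where $R(\tau)=(5+\tau)(7-5\tau)/(16-4\tau^2)$. We have $\ln R(\tau)=\ln\frac{35}{16}-\sum_{i\ge1}c_i\tau^i/i$ with
\[
c_i=(5/7)^i+(-1/5)^i-(1/2)^i-(-1/2)^i\le(5/7)^i.
\]
Therefore $\eta-1.76\,G=\sum_{j\ge0}d_j\tau^{2j}$, where $d_0=\ln2-0.88\ln\frac{35}{16}$ and
\[
d_j=0.88\Bigl(\frac{c_{2j-1}}{2j-1}+\frac{c_{2j}}{2j}\Bigr)-\frac1{2j(2j-1)}\qquad(j\ge1).
\]
To five decimal places,
\[
d_0,\dots,d_4=0.00432,\ -0.02534,\ 0.05134,\ 0.01424,\ 0.00066.
\]
For $j\ge5$ we have $(2j-1)(5/7)^{2j}+2j(5/7)^{2j-1}<1$, and so $d_j<0$. The series converge absolutely at $\tau=1$, where $\eta=G=0$, so $\sum_jd_j=0$.

It follows that the partial sums $D_j=d_0+\dots+d_j$ are positive for all $j\ge2$. Hence
\[
\frac{\eta-1.76\,G}{1-\tau^2}=\sum_{j\ge0}D_j\tau^{2j}\ge0.0043-0.0211\,\tau^2+0.0303\,\tau^4.
\]
This is positive because $0.0211^2<4\cdot0.0043\cdot0.0303$.
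\qed
\end{proof}

\begin{theorem}\label{thm:main}
Every comparator network $C$ on $n\ge2$ channels has size at least
\[
1.38\,n\,I(C)-\tfrac n2\log\lceil\log n\rceil-7n.
\]
In particular $S(n)\ge1.38\,n\log n-O(n\log\log n)$, and a network that sorts a fraction $\rho$ of all permutations has size at least $1.38\,\rho\,n\log n-O(n\log\log n)$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:phi}, \ref{lem:psi} and~\ref{lem:ineq}, every comparator satisfies
\[
\tfrac2n\ge(\Phi_{t-1}-\Phi_t)+1.76\bigl(1-\tfrac1K\bigr)(\Psi_t-\Psi_{t-1}).
\]
Sum over $t$ and apply Lemma~\ref{lem:ends}. Since $I(C)\le K$, we obtain
\[
\tfrac{2s}n\ge I(C)-\log K+1.76\,(I(C)-7).
\]
The first claim follows, and the others come from the bounds on $I(C)$ noted after its definition.
\qed
\end{proof}

\section{Wide Comparators}

We turn to $k$-networks. The idea is that a sorting network must make the origin of each output unpredictable, and that comparisons between very close values cannot help with this. The close values still have to be sorted among themselves, so the cost is paid again at a smaller scale. Charging comparisons between classes of values and recursing inside the classes is the scheme that Kahale et al.~\cite{Kahale} use with two classes. We use about $\sqrt n$ classes.

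The \defemph{weight} of a $k$-network is $W(C)=\sum_S|S|\log|S|$, summed over its sorters $S$. Let $\rho(C)$ be the largest probability, for a uniformly random input permutation, that the output is one prescribed permutation. It is at least the fraction of permutations that $C$ sorts.

\subsection{Origins and Blocks}

Fix $n\ge16$, and let $C$ be a $k$-network on $m$ channels, where $2\le m\le n$. Give it independent standard Gaussian inputs $x=(x_1,\dots,x_m)$. At any stage, channel $u$ carries a value $X_u=x_{o(u)}$, and we call $o(u)$ its \defemph{origin}.

Cut the real line into \defemph{blocks} of length
\[
\delta=1/(k\sqrt m\log^2n),
\]
and let $m_b$ be the number of inputs in block $b$. Once the block of each input is known, so is the block of the value on each channel at every stage. A sorter that receives $j_b$ values from block $b$ sorts them and passes them on to $j_b$ known channels. After renaming channels, the values of block $b$ thus pass through a $k$-network $C_b$ on $m_b$ channels. Given the blocks of all inputs, the input order of $C_b$ is uniformly random.

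\begin{lemma}\label{lem:origins}
At the output of $C$,
\[
\sum_uH(o(u))\le\Bigl(1+\frac2{\log n}\Bigr)W(C)-\E\sum_bW(C_b).
\]
\end{lemma}
\begin{proof}
The left side is zero at the input. We show that a sorter $S$ on $j$ channels increases it by at most
\begin{equation}\label{eq:sorter}
j\log j-\E\sum_bj_b\log j_b+2j/\log n.
\end{equation}
Since $j\le j\log j$, summing over the sorters then proves the lemma.

For $u\in S$, let $a_u$ be the distribution of $o(u)$ just before $S$, and let $\bar a$ be the average of the $a_u$. The function $X_u$ is Lipschitz in $x$, and its gradient is almost everywhere the unit vector $e_{o(u)}$. Thus $a_u=\E\nabla X_u$. The sorter permutes its values, so the distributions just after $S$ also have average $\bar a$. Their entropies therefore sum to at most $jH(\bar a)$.

We group close values using convex clustering~\cite{Clusterpath}. Let $(Y_u)_{u\in S}$ minimise
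\[
\tfrac12\sum_u(Y_u-X_u)^2+\delta\sum_{u<v}|Y_u-Y_v|.
\]
This is a proximal map, so $Y$ is Lipschitz in $x$. The optimality conditions read $Y_u=X_u-\delta\sum_{v\ne u}\sigma_{uv}$, where $\sigma_{uv}=-\sigma_{vu}\in[-1,1]$ is the sign of $Y_u-Y_v$ whenever $Y_u\ne Y_v$. Let $\mathcal K(u)=\{v:Y_v=Y_u\}$. We need three consequences.
\begin{enumerate}
\item $|X_u-Y_u|\le k\delta$.
\item If $Y_u>Y_v$, then $\sigma_{uw}\ge\sigma_{vw}$ for all other $w$, and so $X_u-X_v\ge2\delta$. Hence $\mathcal K(u)$ contains all channels of $S$ whose value lies in the block of $X_u$.
\item Summing the conditions over $\mathcal K(u)$ shows that $Y_u$ is the mean of $X$ over $\mathcal K(u)$, plus a term depending only on the order type of $Y$. Hence, almost everywhere, $\nabla Y_u$ is the mean of $e_{o(v)}$ over $v\in\mathcal K(u)$.
\end{enumerate}

By the third fact, $\tilde a_u=\E\nabla Y_u$ is a probability distribution. Gaussian integration by parts gives $a_u-\tilde a_u=\E[(X_u-Y_u)\,x]$. By Bessel's inequality and the first fact, $\|a_u-\tilde a_u\|_2\le k\delta$, so $\|a_u-\tilde a_u\|_1\le1/\log^2n$. Two distributions on $m$ points at $\ell_1$-distance $\varepsilon\le1/2$ differ in entropy by at most $\varepsilon\log(m/\varepsilon)$~\cite[Thm.~17.3.3]{CT}. Hence
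\[
|H(a_u)-H(\tilde a_u)|\le2/\log n.
\]

Finally, choose $U$ uniformly from $S$ and then $V$ uniformly from $\mathcal K(U)$. Then $V$ is uniform on $S$ and independent of $x$, so $o(V)$ has distribution $\bar a$. Given $U=u$, it has distribution $\tilde a_u$. Given $x$ and $V$, the channel $U$ is uniform on $\mathcal K(V)$. By the data processing inequality,
\[
H(\bar a)-\frac1j\sum_uH(\tilde a_u)=I(o(V);U)\le I(x,V;U)=\log j-\E\log|\mathcal K(V)|.
\]
By the second fact, $j\,\E\log|\mathcal K(V)|\ge\E\sum_bj_b\log j_b$. This proves~\eqref{eq:sorter}.
\qed
\end{proof}

\subsection{Recursion on the Blocks}

\begin{lemma}\label{lem:rec}
Let $n\ge16$ and $L=\log(k\log^3n)$. For every integer $J\ge0$, every $k$-network $C$ on $m\le n$ channels satisfies
\[
W(C)\ge(2-2^{1-J})\,\rho(C)\,m\log m-Jm(2L+12).
\]
\end{lemma}
\begin{proof}
The case $J=0$ is trivial. We pass from $J$ to $J+1$, and may assume $m\ge2$ and $W(C)\le2m\log m$. Write $\rho=\rho(C)$, and let $\mathcal E$ be the event, of probability $\rho$, that the output is in the prescribed order.

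On $\mathcal E$, the origins of the outputs determine the input permutation. Their joint entropy is therefore at least $\rho\log(\rho\,m!)\ge\rho\,m\log m-2m$. By subadditivity of entropy and Lemma~\ref{lem:origins},
\begin{equation}\label{eq:rec}
W(C)\ge\rho\,m\log m-6m+\E\sum_bW(C_b).
\end{equation}

Each $\rho(C_b)$ is at least the conditional probability of $\mathcal E$ given the blocks of all inputs. Moreover $\sum_bm_b\log m_b\ge\frac12m\log m-F$, where $F=\sum_bf(m_b,\sqrt m)\ge0$. Hence
\[
\E\sum_b\rho(C_b)\,m_b\log m_b\ge\tfrac12\rho\,m\log m-\E F.
\]
At most $3k\sqrt m\log^3n$ blocks meet $[-\log n,\log n]$. By superadditivity they contribute at most $m\log(1+3k\log^3n)\le m(L+2)$ to $F$. The other blocks contain at most $m/\log^2n$ inputs in expectation, by Chebyshev's inequality, and each such input contributes at most $\log n$. So $\E F\le m(L+3)$.

Applying the induction hypothesis to each $C_b$ in~\eqref{eq:rec} now gives the claim for $J+1$.
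\qed
\end{proof}

\subsection{A Matching Construction}

The construction below uses standard sampling ideas, in the spirit of Leighton and Plaxton~\cite{LP}. We include it to show that Lemma~\ref{lem:rec} has the right constant.

\begin{lemma}\label{lem:upper}
Let $(\log n)^{\omega(1)}\le k\le n^{o(1)}$. Some $k$-network with $(2+o(1))\,n\log n/(k\log k)$ sorters sorts a fraction $1-o(1)$ of all permutations.
\end{lemma}
\begin{proof}
We build a random network whose sorters list their channels in increasing order. We may use channels beyond $n$ that carry $\infty$, since these values never move and the channels can be deleted afterwards.

Fix an input permutation and one of its Boolean threshold sequences, with $z$ zeros. Say that the sequence has \emph{error} at most $d$ if channels up to $z-d$ carry $0$ and channels above $z+d$ carry $1$. The remaining channels form the \emph{dirty range}. No sorter increases the error.

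A \emph{pass} on an interval of $qk$ channels views it as $k$ consecutive rows of length $q$. It applies $q$ disjoint sorters, each taking one channel from every row, according to independent random permutations of the rows. The number of zeros entering a sorter is a sum of $k$ independent bits, with the same mean for all $q$ sorters. By Hoeffding's inequality, it deviates from the mean by more than $h=\lceil\sqrt{2k\ln n}\,\rceil$ with probability at most $2n^{-4}$. Suppose that this never happens. A pass whose interval contains the dirty range then leaves error at most $(h+1)q=\gamma qk$, where $\gamma=(h+1)/k=k^{-1/2+o(1)}$.

Let $\lambda$ be an integer tending to infinity so slowly that $\lambda=k^{o(1)}$ and $\lambda=o(\log n/\log k)$. Suppose the error is at most $d$. Let $N'$ be the least multiple of $2k$ with $N'\ge4d$, and let $N=\lambda N'$. A \emph{round} first applies passes to consecutive intervals of length $N$. It then applies passes to intervals of length $N'$ centred at their boundaries. One of all these intervals contains the dirty range, so the new error is at most
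\[
\gamma N\le6\lambda\gamma\max(d,k)=k^{-1/2+o(1)}\max(d,k).
\]
The round uses at most $(1+1/\lambda)(n+N)/k$ sorters.

Starting from $d=n$, after $(2+o(1))\log n/\log k$ rounds the error is at most $k/5$. The values of $N$ sum to $O(\lambda n)$, so the number of sorters is as claimed. We finish with $O(n/k)$ further sorters: we sort consecutive intervals of length $2\lfloor k/2\rfloor$, and then the same intervals shifted by $\lfloor k/2\rfloor$.

A union bound over thresholds and sorters shows that the fixed permutation is sorted with probability $1-o(1)$. By averaging, some outcome of the random choices sorts a fraction $1-o(1)$ of all permutations.
\qed
\end{proof}

\begin{theorem}\label{thm:wide}
Let $2\le k\le n^{o(1)}$. Every $k$-network on $n$ channels that sorts a fraction $1-o(1)$ of all permutations, and in particular every sorting $k$-network, has at least
\[
(2-o(1))\,\frac{n\log n}{k\log k}
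\]
sorters. For $k\ge(\log n)^{\omega(1)}$ and networks sorting a fraction $1-o(1)$ of all permutations, the constant $2$ is optimal.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:rec} with $m=n$. Since $L=o(\log n)$, we can let $J\to\infty$ with $JL=o(\log n)$. This gives $W(C)\ge(2-o(1))\,n\log n$, and each sorter has weight at most $k\log k$. Optimality is Lemma~\ref{lem:upper}.
\qed
\end{proof}

We do not claim that the constant in Theorem~\ref{thm:main} is optimal. Lemma~\ref{lem:phi} counts only the uncertainty created by edges that lie in squares, and the other edges may create more. The true leading constant of $S(n)$ remains open, as does the question whether sorting all inputs needs a larger constant than sorting almost all of them.

\end{document}
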